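\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nb}{\bar n}
\newcommand{\jh}{\hat\jmath}
\newcommand{\ii}{\mathrm{i}}
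\newcommand{\hn}[1]{\llbracket #1\rrbracket}
\renewcommand{\Re}{\operatorname{Re}}

\title[The KPZ equation from the Box-Ball system]{The KPZ equation from the Box-Ball system with weakly broken integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the box-ball system in equilibrium, with a carrier that makes an error at each box with probability of order $\e$. The errors conserve balls but destroy solitons. We prove that the height function converges to the stationary KPZ equation on the length scale $\e^{-2}$ and the time scale $\e^{-3}$, and to the Edwards--Wilkinson equation on all length scales between $\e^{-1}$ and $\e^{-2}$. The nonlinearity comes from the current of the deterministic system, and the viscosity is given by Fermi's golden rule on its conserved charges. The same holds for every bijective conservative vertex rule on finite alphabets whose current overlaps with a second local conserved quantity. The proof rests on a hypocoercive estimate that is uniform in $\e$. This estimate also shows that the golden-rule collision operator has a spectral gap.
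\end{abstract}

\maketitle

\section{Introduction}

A one-dimensional many-body system is expected to fluctuate in one of two very different ways. If it is integrable, its conserved quantities are carried by quasi-particles that never decay, and its large-scale behavior is described by generalized hydrodynamics \cite{Sp1}. Rigorous results of this kind are available for hard rods \cite{FO}, the Toda lattice \cite{AN1,AN2} and the box-ball system (BBS) \cite{CS,FNRW,OSS}. In particular, Olla, Sasada and Suda \cite{OSS} proved that BBS solitons of equal size follow one common Brownian motion. They contrast this rigidity with the additive space-time white noise of chaotic systems. For a system with only a few conserved quantities, nonlinear fluctuating hydrodynamics \cite{Sp2} predicts that a generic conserved mode is the slope of a solution of the Kardar--Parisi--Zhang (KPZ) equation
\begin{equation}\label{eq:KPZ}
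\partial_t h=D\,\partial_y^2h+\lambda(\partial_yh)^2+\sqrt{2D\chi}\,\xi ,
\end{equation}
where $\xi$ is space-time white noise.

A real system is at best nearly integrable, so one wants to know how the first behavior turns into the second. Suppose that quasi-particles decay at a small rate $\e$. The physics literature predicts that after a time $\e^{-1}$ the surviving conserved quantities diffuse, with a diffusion constant of order $\e^{-1}$ given by Fermi's golden rule \cite{DBD,FGV}. It also predicts that KPZ behavior takes over much later, on a scale equal to the cube of the mean free time \cite{LLP,LP}; see \cite{ILOS} for simulations of the noisy Toda lattice.

Weak-noise limits are well understood when the deterministic dynamics is linear, see for instance \cite{BOS}. The standard derivations of \eqref{eq:KPZ} concern the opposite regime. In weakly asymmetric particle systems \cite{BG,GJ} and in noisy oscillator chains \cite{ABGS}, a strong noise provides the viscosity and the nonlinear dynamics is a small perturbation. In solvable vertex models \cite{CGST,L} the nonlinearity is again tuned to be small, and there is an exact Cole--Hopf transform. To our knowledge, the KPZ equation has not been derived from an interacting integrable dynamics under a vanishing perturbation.

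In this paper we give such a derivation for the BBS \cite{TS,TM}. Each box $x\in\Z$ holds at most one ball. In one time step a carrier of capacity $K\in\{2,3,\dots,\infty\}$ sweeps from left to right. It picks up each ball for which it has room, and it drops a ball into each empty box while it is loaded. We let the carrier overlook each box independently with probability $\e/2$. This is a symmetric variant of the stochastic BBS of \cite{KKLL}, where a fixed finite number of balls is studied. Bernoulli product measures remain invariant, but soliton numbers are no longer conserved. Let $j(\rho)$ be the mean current at density $\rho$. It does not depend on $\e$.

\begin{claim}[From solitons to the KPZ equation]\label{claim:1}
Start from the Bernoulli measure of density $\rho<1/2$, and observe the integrated current in the frame moving with velocity $j'(\rho)$, on the length scale $L$ and the time scale $\e L^2$. There is $D\in(0,\infty)$ such that the following holds as $\e\to0$.
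\begin{enumerate}
\item If $\e^{-1}\ll L\ll\e^{-2}$, the limit is \eqref{eq:KPZ} with $\lambda=0$.
\item If $L=\e^{-2}$, the limit is \eqref{eq:KPZ} with $\lambda=-j''(\rho)/2$.
\end{enumerate}
\end{claim}

No parameter of the deterministic dynamics is tuned. The role usually played by weak asymmetry is played here by the long mean free path of the solitons.

\begin{claim}[Golden rule and universality]\label{claim:2}
The collision operator, that is, the generator of the errors compressed to the conserved charges of the deterministic dynamics, has a spectral gap. The constant $D$ is obtained by inverting it on the current. These statements and Claim \ref{claim:1} hold for every bijective conservative vertex rule on finite alphabets whose current overlaps with a second local conserved quantity.
\end{claim}

Claim \ref{claim:1} is made precise in Theorem \ref{thm:BBS}, and Claim \ref{claim:2} in Theorems \ref{thm:gap} and \ref{thm:main}. We work in equilibrium and prove convergence of finite-dimensional distributions. The formula for $D$ is variational, and we do not evaluate it in closed form for the BBS.

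We identify the limit as an energy solution, a notion due to Gon\c calves and Jara \cite{GJ}, and apply the uniqueness theorem of Gubinelli and Perkowski \cite{GP}. The obstacle is the second-order Boltzmann--Gibbs principle. Its usual proof relies on the noise alone, which needs a time $m^2/\e$ to relax a fluctuation of wavelength $m$. The true relaxation time is $\e^{-1}+\e m^2$, because solitons transport the fluctuation between errors. At the KPZ scale the usual estimate therefore loses a factor $\e^{-2}$.

We recover this factor by looking only at the rightmost variable on which an observable depends. If that variable is an isolated density fluctuation, the second conservation law converts it into a time derivative plus terms on which the noise acts quickly. This use of conservation laws is the basic mechanism of hypocoercivity in kinetic theory \cite{DMS,V}. Here the rest of the observable evolves by the full many-body dynamics, but it enters only through two commuting contractions, and And\^o's inequality \cite{A} controls them without further information. The viscosity is then identified by a weak compactness argument of the kind used for elliptic operators with a large drift \cite{BHN}. No classification of the conserved charges is needed. We also use standard resolvent and forward--backward martingale arguments, for which we refer to \cite{KLO}.

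Section \ref{sec:BBS} defines the model and states the result for the BBS. Section \ref{sec:tools} introduces general vertex rules and the coordinates used in the proofs, and Section \ref{sec:general} states the general results. The hypocoercive estimate is proved in Section \ref{sec:hypo}. Sections \ref{sec:gap} and \ref{sec:main} prove the general results, and Section \ref{sec:final} applies them to the BBS.

\section{Box-Ball System with errors}\label{sec:BBS}

\subsection{Dynamics}\label{subsec:dyn}

For a box $a\in\{0,1\}$ and an integer load $0\le b\le K$, put
\begin{equation}\label{eq:R}
R(a,b)=\begin{cases}(0,b+1)&\text{if }a=1,\ b<K,\\ (1,b-1)&\text{if }a=0,\ b>0,\\ (a,b)&\text{otherwise.}\end{cases}
\end{equation}
Let $\eta(x,t)$ be the content of box $x$ before sweep $t$, and let $W(x,t)$ be the load with which the carrier reaches it. Independently at each vertex $(x,t)$, the output $(\eta(x,t+1),W(x+1,t))$ is the image under $R$ of the input $(\eta(x,t),W(x,t))$ with probability $1-\e/2$. Otherwise it equals the input.

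Fix $\rho\in(0,1)$, with $\rho<1/2$ if $K=\infty$, and put $z=\rho/(1-\rho)$. A vertex preserves the product law proportional to $z^{a+b}$. Run the model in a quadrant with independent inputs having these marginals. Flipping one corner at a time shows that the variables along any down-right path are again independent with the same marginals. The laws in different quadrants are therefore consistent, and they define a translation-invariant field on $\Z^2$. Each row $\eta(\cdot,t)$ is Bernoulli with density $\rho$. For $\e=0$ this is the stationary BBS, studied for $K=\infty$ in \cite{CKST}.

The mean current is $j(\rho)=\E[W(0,0)]$. The centered height function is defined by $H(0,0)=0$ and
\begin{equation}\label{eq:H}
\begin{aligned}
H(x+1,t)-H(x,t)&=\eta(x,t)-\rho,\\ H(x,t+1)-H(x,t)&=j(\rho)-W(x,t).
\end{aligned}
\end{equation}

\subsection{Scaling limits for the height function}

Let $h$ solve \eqref{eq:KPZ}, starting from a two-sided Brownian motion with variance $\chi$ and $h(0,0)=0$, independent of $\xi$. For $\lambda\ne0$ we mean the Cole--Hopf solution $h=(D/\lambda)\log\mathcal Z$, where $\partial_t\mathcal Z=D\partial_y^2\mathcal Z+(\lambda/D)\sqrt{2D\chi}\,\mathcal Z\xi$. We write
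\[
\mathfrak h_{D,\lambda,\chi}(t,y)=h(t,y)-\E[h(t,0)].
\]
Throughout, $L=L_\e$ is a length scale such that, as $\e\to0$,
\begin{equation}\label{eq:scale}
\e L\to\infty,\qquad \e\sqrt L\to\gamma\in[0,\infty).
\end{equation}
For $t\ge0$ and $y\in\R$ set
\begin{equation}\label{eq:heps}
h^\e(t,y)=L^{-1/2}H\big(\lfloor j'(\rho)\e L^2t+Ly\rfloor,\lfloor\e L^2t\rfloor\big).
\end{equation}

\begin{theorem}\label{thm:BBS}
Assume either that $K=\infty$ and $\rho<1/2$, or that $2\le K<\infty$ and $\rho\neq1/2$. Then the constant $D=D(K,\rho)$ defined in \eqref{eq:D} belongs to $(0,\infty)$. Under \eqref{eq:scale}, the finite-dimensional distributions of $h^\e$ converge to those of $\mathfrak h_{D,\lambda,\chi}$, with
\[
\lambda=-\tfrac12\gamma j''(\rho),\qquad\chi=\rho(1-\rho).
\]
\end{theorem}

\begin{remark}
For $K=\infty$ we have $j(\rho)=\rho/(1-2\rho)$, so $\lambda=-2\gamma(1-2\rho)^{-3}$. For finite $K\ge2$, the function $j$ is rational and not affine, so $j''$ has only finitely many zeros.
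\end{remark}

\begin{remark}
After a time $T$ with $\e^{-1}\ll T\ll\e^{-3}$, the fluctuations along the characteristic are thus Gaussian and of order $(T/\e)^{1/4}$. At $T\asymp\e^{-3}$ they are of order $T^{1/3}$ and follow the KPZ crossover law, whose large-time limit is the Baik--Rains law \cite{BCFV}.
\end{remark}

\section{Light-cone coordinates}\label{sec:tools}

\subsection{Vertex rules}

A \emph{vertex rule} consists of a set $\mathbb A$ of box states, a set $\mathbb B$ of carrier states, a ball number $|\cdot|\in\Z_{\ge0}$ on each, and a bijection $R$ of $\mathbb A\times\mathbb B$ that preserves $|a|+|b|$. We assume one of the following.
\begin{itemize}
\item[(F)] Both sets are finite, and on each of them the values of $|\cdot|$ form an interval of integers containing $0$ and $1$.
\item[(I)] $\mathbb A=\{0,1\}$, $\mathbb B=\Z_{\ge0}$, and $|\cdot|$ is the identity.
\end{itemize}
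At each vertex, with probability $\e$, the output of $R$ is replaced by a uniformly chosen pair with the same number of balls. For the rule \eqref{eq:R} this is the model of Section \ref{subsec:dyn}.

Fix $z>0$, with $z<1$ in case (I), and construct the stationary field from the weights $z^{|a|+|b|}$ as before. From now on $\eta$ and $W$ denote the ball numbers of a box and of a carrier. Their means are $\rho$ and $j(\rho)$, and their variances are $\chi_1$ and $\chi_2$. Thus $j'(\rho)=\chi_2/\chi_1$. We keep the definitions \eqref{eq:H} and \eqref{eq:heps}, and in the rest of the paper we put $\chi=\chi_1+\chi_2$.

The dynamics is strictly local if time is measured across diagonals. Let $\omega_s(x)\in\mathbb A\times\mathbb B$ be the input of the vertex $(x,s-x)$. We call it the state of \emph{cell} $x$ at time $s$. Then $(\omega_s)_{s\in\Z}$ is a stationary Markov chain with a product law $\mu$. One step has two stages. First each cell is resampled with probability $\e$, given its number of balls. This produces a configuration $\omega^\sharp_s$. Then $\omega_{s+1}=\Phi(\omega_s^\sharp)$, where $\Phi$ applies $R$ in each cell and moves each carrier one cell to the right.

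We regard carriers and boxes as \emph{sites}, ordered as
\[
\dots,\ \text{carrier }x,\ \text{box }x,\ \text{carrier }x+1,\ \text{box }x+1,\ \dots
\]
A \emph{bond} is a pair of adjacent sites. For an interval $\Lambda$ of sites, let $\Pi_\Lambda$ be the conditional expectation given the number of balls in $\Lambda$ and the configuration outside $\Lambda$. We write $\Pi_x$ for the bond that forms cell $x$, and $\Pi_x'$ for the bond (box $x$, carrier $x+1$).

We work in the complex space $L^2(\mu)$, with norm $\|\cdot\|$. The transition operator is
\[
P=NU,\qquad UF=F\circ\Phi,\qquad N=(1-\e)^{\cK},\qquad\cK=\sum_x(1-\Pi_x).
\]
The operator $U$ is unitary and multiplicative, and $\Pi_xU=U\Pi_x'$. Put
\[
\cK_\e=\e^{-1}(1-N),\qquad\cE(F)=\langle F,\cK F\rangle,\qquad\cE_\e(F)=\langle F,\cK_\e F\rangle\le\cE(F),
\]
and write $\cE(\cdot,\cdot)$ for the associated sesquilinear form.

\subsection{Local functions}

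Let $n_x=\eta_x+W_x$ be the number of balls in cell $x$. A bar denotes centering, and an omitted index is $0$. Let $\tau$ be the shift, so that $\tau^xn=n_x$. A function is \emph{local} if it depends on finitely many cells and grows at most polynomially in their ball numbers.

Choose an orthonormal basis of one-cell functions that consists of local eigenfunctions of $\Pi_0$ and contains the constant $1$. Finite products of translates of these functions form an orthonormal basis of $L^2(\mu)$ that diagonalizes $\cK$. We call it the \emph{product basis}.

For local $g$, let $\tilde g$ be its expectation, viewed as a function of $\E[n]$ as $z$ varies. Its derivatives are evaluated at our fixed $z$. Thus $\chi\tilde g'=\sum_x\E[g\nb_x]$. We call $g$
\begin{itemize}
\item \emph{neutral} if $\E[g]=\tilde g'=0$,
\item \emph{flat} if in addition $\tilde g''=0$,
\item \emph{balanced} if $\tilde g$ vanishes identically.
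\end{itemize}
A function supported in $\Lambda$ is balanced if and only if $\Pi_\Lambda g=0$. The following static facts are proved in Appendix \ref{app:static}.

\begin{lemma}\label{lem:static}\mbox{}
\begin{enumerate}
\item Let $g$ be balanced and supported in an interval $\Lambda$ of at least two sites. Then $g=\sum_eg_e$, where $e$ runs over the bonds of $\Lambda$, each $g_e$ is local and supported in $\Lambda$, and $\Pi_eg_e=0$. The maps $g\mapsto g_e$ can be chosen linear.
\item Let $g$ be neutral, and let $\Lambda$ consist of $M$ consecutive cells that contain its support. Then $M\|\Pi_\Lambda g\|^2\to0$ as $M\to\infty$.
\end{enumerate}
\end{lemma}

The current between cells is $W$. We put
\[
v=\widetilde W'=\chi_2/\chi,\qquad\beta=\tfrac12\widetilde W'',\qquad\jh=\bar W-v\nb .
\]
Since $\widetilde W(\rho+j(\rho))=j(\rho)$, we have
\begin{equation}\label{eq:convert}
j'(\rho)=\frac v{1-v},\qquad\jh=(1-v)\big(\bar W-j'(\rho)\bar\eta\big),\qquad\beta=\tfrac12(1-v)^3j''(\rho).
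\end{equation}

\subsection{Decomposition according to the rightmost cell}

Let $\cF_x$ be generated by the cells $y\le x$, and put
\[
\Delta_x=\E[\,\cdot\,|\cF_x]-\E[\,\cdot\,|\cF_{x-1}],\qquad\cH=\Delta_0L^2(\mu),\qquad\cH_0=\cH\ominus\mathbb C\nb .
\]
The centered functions form the orthogonal sum of the spaces $\tau^x\cH$. Hence
\[
[F]_k=\sum_xe^{\ii kx}\Delta_0\tau^xF
\]
defines a unitary map from them onto $L^2([-\pi,\pi],dk/2\pi;\cH)$. We say that a centered $F$ has \emph{width} $M$ if at most $M$ of the functions $\Delta_xF$ are nonzero. Then $[F]_k$ is defined for every $k$, and
\[
\|[F]_k\|\le\sqrt M\|F\|,\qquad[\tau F]_k=e^{-\ii k}[F]_k .
\]
For $h\in\cH$ we have $[h]_k=h$. Also $\langle[F]_0,[G]_0\rangle=\sum_x\langle\tau^xF,G\rangle$, so $\cH$ is the usual Hilbert space of extensive observables.

Each $\Pi_x$ commutes with $\Delta_0$, so $N$ and $\cK$ act on $\cH$. The operator $U$ maps $L^2(\cF_0)$ into itself, and $U^{-1}$ maps $L^2(\cF_{-2})$ into $L^2(\cF_{-1})$. Therefore $Uh=U_0h+\tau^{-1}U_1h$ for $h\in\cH$, where $U_0$ and $U_1$ are contractions on $\cH$. It follows that
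\[
[UF]_k=U(k)[F]_k,\qquad U(k)=U_0+e^{\ii k}U_1 .
\]
The operator $U(k)$ is unitary for almost every $k$, hence for every $k$. Conservation of balls gives $U(0)\nb=N\nb=\nb$ and $U^{-1}n_{-1}=\eta_{-1}+W_0$. The last identity implies
\begin{equation}\label{eq:U1}
\langle\nb,U_1h\rangle=\langle\nb_{-1},Uh\rangle=\langle\bar W,h\rangle,\qquad h\in\cH .
\end{equation}

\section{General vertex rules}\label{sec:general}

A \emph{local conservation law} is a pair $(f,J)$ of real centered local functions with
\begin{equation}\label{eq:cons}
Uf=f+(1-\tau)J .
\end{equation}
For example, $(\nb,U\bar W)$ is one. Apply $[\,\cdot\,]_k$ to \eqref{eq:cons}, differentiate at $k=0$ and pair with $\nb$. With \eqref{eq:U1}, this gives
\begin{equation}\label{eq:overlap}
\langle\jh,[f]_0\rangle=\chi(\tilde J'-v\tilde f').
\end{equation}
Our only assumption on the deterministic dynamics is the following.
\begin{itemize}
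\item[(B)] There is a local conservation law with $\tilde J'\ne v\tilde f'$.
\end{itemize}
By \eqref{eq:overlap}, this says that a local charge gives a positive Mazur bound \cite{M} on the Drude weight.

The space of conserved charges that are orthogonal to the ball number and have finite energy is
\[
\cI=\{u\in\cH_0:\ U(0)u=u,\ \cE(u)<\infty\}.
\]
Its elements need not be local or quasi-local. For $u\in\cI$ we have $\langle u,NU(0)u\rangle=\|u\|^2-\e\cE(u)+o(\e)$. The restriction of $\cE$ to $\cI$ is thus the quadratic form of the golden-rule collision operator.

\begin{theorem}\label{thm:gap}
Assume \textup{(B)}. Then there is $C<\infty$ such that $\|u\|^2\le C\cE(u)$ for all $u\in\cI$. Moreover
\begin{equation}\label{eq:D}
D=\frac1{\chi_1}\sup_{u\in\cI}\Big\{2\Re\big\langle\bar W-j'(\rho)\bar\eta,u\big\rangle-\cE(u)\Big\}
\end{equation}
belongs to $(0,\infty)$, and the supremum is attained.
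\end{theorem}

\begin{theorem}\label{thm:main}
Assume \textup{(B)} and \eqref{eq:scale}. Then the finite-dimensional distributions of $h^\e$ converge to those of $\mathfrak h_{D,\lambda,\chi_1}$, where $D$ is given by \eqref{eq:D} and $\lambda=-\gamma j''(\rho)/2$.
\end{theorem}

\begin{remark}
The rule $R$ need not satisfy a Yang--Baxter equation. As a check on the constants, take $\mathbb A=\mathbb B=\{0,1\}$ and $R=\mathrm{id}$. Then $\bar W-\bar\eta$ lies in $\cI$ and is an eigenvector of $\cK$ with eigenvalue $1$, so $D=2$. A single ball in this model starts horizontal runs at rate $\e/2$, and each run has second moment asymptotic to $8/\e^2$. Its variance therefore grows at rate $4/\e=2D/\e$.
\end{remark}

We assume (B) throughout Sections \ref{sec:hypo}--\ref{sec:main}.

\section{A hypocoercive estimate}\label{sec:hypo}

Fix $\Gamma\ge1$. In this section the parameters are $\e$, a wave number $k$, and a length $\ell$ with
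\[
\e^{-1}\le\ell\le\Gamma\e^{-2}.
\]
Constants never depend on $\e$, $k$ or $\ell$. We abbreviate $[F]_k$ to $[F]$.

\subsection{Norms}

On $\cH$ define
\[
Q=e^{-\ii kv}NU(k),\qquad A=(\e\ell)^{-2}+\e^{-1}(1-Q),\qquad\|w\|_1^2=\Re\langle w,Aw\rangle .
\]
Let $\|\cdot\|_{-1}$ be the norm dual to $\|\cdot\|_1$. Put
\[
|h|_*=\|A^{-1}h\|_1,\qquad\hn h=\inf_{V\in\cH}\big\{\|h-AV\|_{-1}+\|V\|+\|V\|_1\big\}.
\]
The norm $|h|_*$ controls the sum of $h$ over $\e\ell^2$ time steps in the moving frame, see Lemma \ref{lem:var}. We have $|h|_*^2=\Re\langle h,A^{-1}h\rangle=\|(A^*)^{-1}h\|_1^2$. In particular $|h|_*\le\|h\|_{-1}$, and hence
\begin{equation}\label{eq:chain}
|h|_*\le\hn h\le\|h\|_{-1}\le\e\ell\|h\|.
\end{equation}
If $A^*w=h'+h''$, then writing $h=(h-AV)+AV$ gives
\begin{equation}\label{eq:dual}
|\langle h,w\rangle|\le\hn h\,\max\{\|w\|_1,\|h'\|,\|h''\|_{-1}\}.
\end{equation}
The choice $V=\e w$ gives
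\begin{equation}\label{eq:cob}
\hn{(1-Q)w}\le3\e\|w\|+\big(\e\|w\|\,\|(1-Q)w\|\big)^{1/2}.
\end{equation}
Finally, $2|\langle w,Qw\rangle|\le\langle w,Nw\rangle+\langle U(k)w,NU(k)w\rangle$. Therefore
\begin{equation}\label{eq:dir}
\cE_\e(w)+\cE_\e(U(k)w)\le2\|w\|_1^2,\qquad\|\cK_\e w\|_{-1}^2\le2\cE_\e(w).
\end{equation}

The next lemma is all that we use about the noise.

\begin{lemma}\label{lem:noise}
If $F$ has finite width and $\Pi_eF=0$ for some bond $e$, then
\[
\|[F]\|_{-1}\le2\|F\|+2\sqrt\e\,\|[F]\| .
\]
\end{lemma}

\begin{proof}
Suppose first that $e$ is a cell. By translation we may take cell $0$. Since $\tau^xF=(1-\Pi_x)\tau^xF$,
\[
|\langle[F],w\rangle|\le\sum_x\|\Delta_0\tau^xF\|\,\|(1-\Pi_x)w\|\le\|F\|\,\cE(w)^{1/2}.
\]
Split $w=w'+w''$ according to $\cK\le1/\e$ and $\cK>1/\e$. As $2\cK_\e\ge\min(\cK,1/\e)$, we have $\cE(w')\le2\cE_\e(w)$ and $\|w''\|^2\le2\e\cE_\e(w)$. So
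\[
|\langle[F],w\rangle|\le\big(\|F\|+\sqrt\e\,\|[F]\|\big)(2\cE_\e(w))^{1/2},
\]
and \eqref{eq:dir} applies. If instead $\Pi'_xF=0$, then $\Pi_xUF=0$ and $\langle[F],w\rangle=\langle[UF],U(k)w\rangle$. We then use the term $\cE_\e(U(k)w)$ in \eqref{eq:dir}.
\end{proof}

\subsection{Isolated density fluctuations}

By (B), linear combinations of $(f,J)$ and $(\nb,U\bar W)$ give local conservation laws $(f_1,J_1)$ and $(f_2,J_2)$ such that
\begin{equation}\label{eq:normal}
f_1-\nb,\qquad J_1,\qquad f_2,\qquad J_2-\nb\qquad\text{are neutral.}
\end{equation}
With errors, these laws become
\begin{equation}\label{eq:Pf}
Pf_i=f_i+(1-\tau)J_i-\e g_i,\qquad g_i=\cK_\e Uf_i .
\end{equation}
Here $g_i$ is a polynomial in $\e$ with balanced local coefficients. Choose $r_0$ such that all these functions depend only on the cells in $[-r_0,r_0]$, and put $r=2r_0+2$.

Let $\cB=L^2(\cF_{-r})$. We decompose $\cH$ orthogonally as
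\[
\cH=\cB\nb\oplus\cC,\qquad h=b_h\nb+c_h,\qquad b_h=\chi^{-1}\E[h\nb|\cF_{-r}].
\]
In an element of $\cB\nb$, the rightmost variable is a density fluctuation separated from all other variables. Our aim is to bound
\[
\Theta=\sup\{\hn c:\ c\in\cC,\ \|c\|\le1\}
\]
uniformly in the parameters. By \eqref{eq:chain}, $\Theta$ is finite.

On $\cB$ we have the commuting contractions
\[
B=e^{-\ii kv}P,\qquad Z=e^{-\ii k}\tau^{-1}.
\]
Let $b\in\cB$, and let $g$ be centered and supported in $[-r_0,r_0]$. Then $bg$ has width $2r_0+1$, and $Ub$ and $Ug$ depend on disjoint sets of cells. Hence
\begin{equation}\label{eq:BZ}
Q[b\,g]=[Bb\cdot Pg],\qquad[b\cdot\tau g]=[Zb\cdot g].
\end{equation}
For $0<\kappa\le1$ put $\cR_\kappa=(1+\kappa-Z)^{-1}$.

\begin{lemma}\label{lem:transport}
For all $b\in\cB$ and $0<\kappa\le1$,
\[
\hn{b\nb}\le C(1+\Theta)\big(\|b\|+\e\|\cR_\kappa b\|\big)+C\e\ell\kappa\|\cR_\kappa b\| .
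\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $g$ be neutral and supported in $[-r_0,r_0]$. We claim that
\begin{equation}\label{eq:neutral}
\hn{[bg]}\le C_g(1+\Theta)\|b\| .
\end{equation}
Let $g^\circ=\chi^{-1}\sum_y\E[g\nb_y]\nb_y$. Its coefficients sum to zero, so it is balanced. Lemmas \ref{lem:static}(1) and \ref{lem:noise} give $\|[bg^\circ]\|_{-1}\le C_g\|b\|$. The function $g-g^\circ$ is orthogonal to every $\nb_y$. For $|y|\le r_0$ we therefore have $\E[b\,\Delta_y(g-g^\circ)\,\nb_y|\cF_{-r_0-1}]=0$. Since $y-r<-r_0-1$, this shows that $[b(g-g^\circ)]\in\cC$. This proves \eqref{eq:neutral}.

\emph{Step 2.} Put $\cN(b)=\|(1-B)b\|+\|(1-Z)b\|+\e\|b\|$. By \eqref{eq:Pf} and \eqref{eq:BZ},
\[
(1-Q)[bf_i]=[(1-B)b\cdot f_i]-[(1-Z)Bb\cdot J_i]+\e[Bb\cdot g_i].
\]
The right side has norm at most $C\cN(b)$ in $\cH$. So \eqref{eq:cob} gives $\hn{(1-Q)[bf_i]}\le C\cN(b)$. By \eqref{eq:normal} and \eqref{eq:neutral}, the cases $i=1$ and $i=2$ now yield, respectively,
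\[
\hn{(1-B)b\cdot\nb}\le C(1+\Theta)\cN(b),\qquad\hn{(1-Z)Bb\cdot\nb}\le C(1+\Theta)\cN(b).
\]
We have $1-Z=(1-Z)B+(1-B)(1-Z)$ and $\cN((1-Z)b)\le2\cN(b)$. Hence
\begin{equation}\label{eq:two}
\hn{(1-B)b\cdot\nb}+\hn{(1-Z)b\cdot\nb}\le C(1+\Theta)\cN(b).
\end{equation}

\emph{Step 3.} We write a general $b$ as a time derivative plus a space derivative. On the closed bidisc $|\zeta_1|,|\zeta_2|\le1$, put $\alpha_i=(1+\kappa-\zeta_i)^{1/2}$ and
\[
X_1=\frac{\alpha_1+3\alpha_2}{(\alpha_1+\alpha_2)^3},\qquad X_2=\frac{3\alpha_1+\alpha_2}{(\alpha_1+\alpha_2)^3}.
\]
Then $\alpha_1^2X_1+\alpha_2^2X_2=1$. Since $|\arg\alpha_i|<\pi/4$, we have $|\alpha_1+\alpha_2|^2\ge|\alpha_1|^2+|\alpha_2|^2$. Thus $|\alpha_{i'}^2X_i|\le4$ for all $i,i'$.

And\^o's inequality \cite{A} states that $\|X(B,Z)\|\le\sup_{|\zeta_1|,|\zeta_2|\le1}|X|$ for commuting contractions $B,Z$ and polynomials $X$. By power series expansion it holds for functions holomorphic near the closed bidisc. So the vectors $b_i=X_i(B,Z)b$ satisfy
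\begin{gather*}
b=(1-B)b_1+(1-Z)b_2+\kappa(b_1+b_2),\\
\|(1+\kappa-B)b_i\|\le4\|b\|,\qquad\|(1+\kappa-Z)b_i\|\le4\|b\|,\qquad\|b_i\|\le4\|\cR_\kappa b\| .
\end{gather*}
Since $\kappa\|\cR_\kappa\|\le1$, it follows that $\cN(b_i)\le16\|b\|+4\e\|\cR_\kappa b\|$. Apply \eqref{eq:two} to the first two terms of $b$, and \eqref{eq:chain} to the last one.
\end{proof}

\subsection{Closing the estimate}

Lemma \ref{lem:transport} bounds $\cB\nb$ in terms of $\cC$. In the other direction, the noise replaces an element of $\cC$ by a vector of much smaller norm.

\begin{lemma}\label{lem:spread}
For every $\delta>0$ there are $M$ and $C_\delta$ with the following property. For each $c\in\cC$ there is $h\in\cH$ with
\[
\|c-h\|_{-1}\le C_\delta\|c\|,\qquad\|h\|\le\delta\|c\|,\qquad\E[b_h|\cF_{-r-M}]=0 .
\]
\end{lemma}

\begin{proof}
We construct $F\in\bigoplus_{x=0}^M\tau^x\cH$ such that:
\begin{itemize}
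\item[(a)] $c-F=\sum_eF_e$, where $\Pi_eF_e=0$, each $F_e$ has width $M+1$, and $\sum_e\|F_e\|\le C_M\|c\|$;
\item[(b)] $\|[F]\|\le\delta_M\|c\|$, where $\delta_M\to0$ as $M\to\infty$;
\item[(c)] $\E[F\nb_x|\cF_{-r}]=0$ for all $x\ge0$.
\end{itemize}
By Lemma \ref{lem:noise}, $h=[F]$ is then as required for large $M$.

Let $\mathcal O$ be the space of functions of cell $0$ that are orthogonal to $1$ and $\nb$. Then
\[
\cC=\big(L^2(\cF_{-1})\ominus L^2(\cF_{-r})\big)\nb\ \oplus\ \big(L^2(\cF_{-1})\otimes\mathcal O\big),
\]
and we treat the two summands separately.

For $c=a\nb$ in the first summand, take $F=aM^{-1}\sum_{x=0}^{M-1}\nb_x$. Property (a) follows from Lemma \ref{lem:static}(1), and (c) from $\E[a|\cF_{-r}]=0$. Translates of $a$ at distance at least $r$ are orthogonal, so (b) holds with $\delta_M^2=2r/M$.

For the second summand in case (F), take $F=\Pi_\Lambda c$, where $\Lambda$ consists of the cells $0,\dots,M-1$. The space $\mathcal O$ is finite-dimensional and its elements are neutral. So (a) and (b) follow from Lemma \ref{lem:static}, after tensoring with the identity of $L^2(\cF_{-1})$. Property (c) holds because $\Pi_\Lambda\nb_x$ is orthogonal to $\mathcal O$.

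For the second summand in case (I), let $\phi\in\mathcal O$, and let $\phi_i$ be the sum of $\phi$ over the cell states with $i$ balls. Put
\[
G_\phi(i)=(1-\rho)^{-1}\sum_{m\ge1}z^{m-1}\phi_{i+m},\qquad i\ge-1 .
\]
Then $G_\phi(-1)=0$ because $\E[\phi]=0$, and $(1-\rho)G_\phi(i-1)-\rho G_\phi(i)=\phi_i$. This means that $\Pi_0(\phi-G_\phi(W)\bar\eta)=0$. Pairing with $\nb$ gives $\E[G_\phi(W)]=0$. Young's inequality, applied to the sequence $z^{i/2}\phi_i$, gives $\|G_\phi(W)\|\le C\|\phi\|$. Tensoring the map $\phi\mapsto G_\phi(W)$ with the identity, we obtain $a\in\cH$ that does not depend on box $0$ and satisfies $\|a\|\le C\|c\|$ and $\Pi_0(c-a\bar\eta)=0$.

Take $F=aM^{-1}\sum_{x=1}^M\bar\eta_x$. Property (a) follows from Lemma \ref{lem:static}(1), applied to $\bar\eta_0-M^{-1}\sum_{x=1}^M\bar\eta_x$ on the interval from box $0$ to box $M$. The translates of $a$ are orthogonal, which gives (b). Finally, $\E[a|\cF_{-1}]=0$ gives (c).
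\end{proof}

\begin{proposition}\label{prop:key}
For all sufficiently small $\e$, all $c\in\cC$ and all $b\in\cB$,
\begin{align}
\hn c&\le C\|c\|,\label{eq:K1}\\
\hn{(1-Z)b\cdot\nb}&\le C\big(\|(1-Z)b\|+\e\|b\|\big),\label{eq:K2}\\
\hn{b\nb}&\le C\sqrt M\|b\|\qquad\text{if }\E[b|\cF_{-r-M}]=0.\label{eq:K3}
\end{align}
\end{proposition}

\begin{proof}
If $\E[b|\cF_{-r-M}]=0$, then $Z^ib$ and $Z^{i'}b$ are orthogonal for $|i-i'|\ge M$. Expanding $\cR_\kappa$ in powers of $Z$ gives
\begin{equation}\label{eq:Rk}
\|\cR_\kappa b\|\le\sqrt{M/\kappa}\,\|b\| .
\end{equation}
Let $c\in\cC$ with $\|c\|=1$, and take $h$ from Lemma \ref{lem:spread}. Apply Lemma \ref{lem:transport} to $b_h$ with $\kappa=M\e^2$, which is at most $1$ for small $\e$. By \eqref{eq:Rk},
\[
\hn c\le\|c-h\|_{-1}+\hn{c_h}+\hn{b_h\nb}\le C_\delta+\delta\Theta+C\delta(1+\Theta)+C\delta M\e^2\ell ,
\]
where $C$ does not depend on $\delta$. Choose $\delta$ with $(1+C)\delta\le1/2$ and take the supremum over $c$. Since $\Theta<\infty$ and $\e^2\ell\le\Gamma$, this proves \eqref{eq:K1}.

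For \eqref{eq:K2}, apply Lemma \ref{lem:transport} to $(1-Z)b$, use $\|\cR_\kappa(1-Z)\|\le2$, and let $\kappa\to0$. For \eqref{eq:K3}, take $\kappa=\e^2$ and use \eqref{eq:Rk}.
\end{proof}

\subsection{Consequences for local functions}

For $m\ge1$ put
\[
\theta_m(i)=\frac{2(m-i)_+}{m(m+1)},\qquad\nb^{(m)}=\sum_{i\ge0}\theta_m(i)\nb_i,\qquad q_m=\nb_{-r}\,\nb^{(m)} .
\]
The function $q_m$ is neutral and $\tilde q_m''=2$. With $Z_m=\sum_{i\ge0}\theta_m(i)Z^i$, we have $[b\,\nb^{(m)}]=Z_mb\cdot\nb$. For $m\le m'$ we can write $Z_m-Z_{m'}=(1-Z)\sum_{0\le i<m'}a_iZ^i$ with $|a_i|\le1$. The vectors $Z^i\nb_{-r}$ are orthogonal, so Proposition \ref{prop:key} gives
\begin{equation}\label{eq:BG}
\|[q_m]\|\le\frac C{\sqrt m},\qquad\hn{[q_1]}\le C,\qquad\hn{[q_m-q_{m'}]}^2\le C\Big(\frac1m+\e^2m'\Big).
\end{equation}
The last bound is the second-order Boltzmann--Gibbs estimate at weak noise.

We call a sequence of parameters \emph{admissible} if $\e\to0$, $\e\ell\to\infty$ and $k\ell$ is bounded. Along such a sequence, \eqref{eq:chain} shows that $\hn h\to0$ whenever $\|h\|=O(|k|)$. In particular, $[g]_k$ and $[g]_0$ are interchangeable for a fixed centered local $g$. Put
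\[
\mathcal D=\{[g]_0:\ g\text{ is flat}\}.
\]
This space is dense in $\cH_0$. Indeed, the local elements $g$ of $\cH_0$ are dense in it and neutral, the function $g-\frac12\tilde g''q_m$ is flat, and $\|[q_m]_0\|\to0$.

\begin{lemma}\label{lem:limit}
There is $C$ such that $\limsup\hn h\le C\|h\|$ for every $h\in\mathcal D$ and every admissible sequence.
\end{lemma}

\begin{proof}
The function $h=[g]_0$ differs from $g$ by a gradient, so it is local and flat. Write $h=b\nb+c$ with $b=b_h$ and $c=c_h$. Then $b$ is local and centered, and $\tilde c''=-2\tilde b'$. Since $c\in\cC$,
\[
\chi^2\tilde c''=\E\Big[c\Big(\nb_0^2+2\sum_{-r<y<0}\nb_y\nb_0\Big)\Big].
\]
So $|\tilde b'|\le C\|h\|$. Thus $b=\tilde b'\,\nb_{-r}+b^\circ$, where $b^\circ$ is neutral and $\|b^\circ\|\le C\|h\|$. By \eqref{eq:K1} and \eqref{eq:K3}, it remains to estimate $b^\circ\nb$.

Let $\Lambda$ consist of the cells in $(-r-M,-r]$, with $M$ large. Put $b^1=\Pi_\Lambda b^\circ$ and $b^2=b^\circ-b^1$. Then
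\[
b^\circ\nb=b^1\nb+(1-Z_m)b^2\cdot\nb+[b^2\,\nb^{(m)}].
\]
We estimate the three terms in the norm $\hn\cdot$. By \eqref{eq:K3} and Lemma \ref{lem:static}(2), the first tends to zero as $M\to\infty$, uniformly in the parameters. By \eqref{eq:K2}, the second is at most $C(1+\e m)\|b^\circ\|$. For the third, $b^2$ is balanced, so Lemmas \ref{lem:static}(1) and \ref{lem:noise} bound it by $C_{h,M}(m^{-1/2}+\sqrt\e)$. Let $\e\to0$, then $m\to\infty$, and then $M\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

Take $k=0$ and $\ell=\e^{-2}$, and let $u\in\cI$. Then
\[
A^*u=\e^2u+U(0)^*\cK_\e u,\qquad\|u\|_1^2=\e^2\|u\|^2+\cE_\e(u).
\]
By \eqref{eq:dir}, $\|U(0)^*\cK_\e u\|_{-1}^2\le2\cE(u)$. Let $\e\to0$ in \eqref{eq:dual} and use Lemma \ref{lem:limit}. This gives
\[
|\langle h,u\rangle|\le C\|h\|\,\cE(u)^{1/2},\qquad h\in\mathcal D .
\]
Since $\mathcal D$ is dense in $\cH_0$, we obtain $\|u\|^2\le C\cE(u)$.

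The form $\cE$ is closed, so $(\cI,\cE)$ is a Hilbert space. There is therefore a unique $u_*\in\cI$ with
\begin{equation}\label{eq:ustar}
\cE(u_*,w)=\langle\jh,w\rangle\qquad\text{for all }w\in\cI .
\end{equation}
By uniqueness, $u_*$ is real. It is nonzero, because $[f_2]_0\in\cI$ and $\langle\jh,[f_2]_0\rangle=\chi$ by \eqref{eq:overlap}. Put
\[
D_0=\cE(u_*)/\chi\in(0,\infty).
\]
By \eqref{eq:convert}, the supremum in \eqref{eq:D} is attained at $u_*/(1-v)$. Since $\chi_1=(1-v)\chi$,
\begin{equation}\label{eq:DD0}
D=(1-v)^{-3}D_0 .
\end{equation}
This proves Theorem \ref{thm:gap}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Replacement of the current}

From now on $m=\lceil1/\e\rceil$. The next proposition splits the current into a quadratic term, a time derivative and a gradient.

\begin{proposition}\label{prop:replace}
Along every admissible sequence,
\begin{align}
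\big|\jh-\beta[q_m]-\cK_\e u_*\big|_*&\to0,\label{eq:rep1}\\
\big|\cK_\e u_*-\e^{-1}(1-Q)u_*-\ii k\e^{-1}D_0\nb\big|_*&\to0 .\label{eq:rep2}
\end{align}
For small $\e$, both norms are bounded uniformly over bounded ranges of $k\ell$.
\end{proposition}

\begin{proof}
Let $h_\e$ be the vector in \eqref{eq:rep1} and put $w_\e=(A^*)^{-1}h_\e$. Then $|h_\e|_*^2=\|w_\e\|_1^2=\Re\langle h_\e,w_\e\rangle$. Since $\jh\in\cC$, the bounds \eqref{eq:K1} and \eqref{eq:BG} show that $\jh-\beta[q_m]$ is bounded both in $\cH$ and in the norm $\hn\cdot$. By \eqref{eq:dir}, $\|\cK_\e u_*\|_{-1}$ is bounded. Hence $\|w_\e\|_1\le C$, and \eqref{eq:dual} gives
\begin{equation}\label{eq:weps}
|\langle h,w_\e\rangle|\le C\hn h,\qquad h\in\cH .
\end{equation}
By Lemma \ref{lem:limit} and a diagonal argument, every subsequence has a further subsequence along which
\[
\langle h,w_\e\rangle\to\langle h,w\rangle\qquad\text{for all }h\in\mathcal D ,
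\]
for some $w\in\cH_0$. We show that $w\in\cI$.

Let $h\in\cH$ be local. Then $h-Uh$ is balanced, so $h-U(0)h\in\mathcal D$. Moreover
\[
h-U(0)h=(1-Q)h-\e\cK_\e U(0)h+O(|k|).
\]
By \eqref{eq:cob}, \eqref{eq:dir} and $\cE_\e\le\e^{-1}\|\cdot\|^2$, the right side tends to zero in the norm $\hn\cdot$. So $\langle h-U(0)h,w\rangle=0$, and therefore $U(0)w=w$.

Next, $\cK_\e h$ is a polynomial in $\e$ with coefficients in $\mathcal D$ and constant term $\cK h$. Thus $\langle\cK_\e h,w_\e\rangle\to\langle\cK h,w\rangle$. By \eqref{eq:dir},
\begin{equation}\label{eq:Kw}
|\langle\cK_\e h',w_\e\rangle|\le C\cE(h')^{1/2}\qquad\text{for all }h'\in\cH .
\end{equation}
Taking for $h$ the truncations of $w$ in the product basis shows that $\cE(w)<\infty$. Hence $w\in\cI$. Taking for $h$ the truncations of $u_*$, and applying \eqref{eq:Kw} to $u_*-h$, shows that
\[
\langle\cK_\e u_*,w_\e\rangle\to\cE(u_*,w).
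\]

For fixed $M$, the function $\jh-\beta q_M$ is flat. By \eqref{eq:BG} and \eqref{eq:weps}, both $\limsup|\langle[q_M-q_m],w_\e\rangle|$ and $|\langle[q_M]_0,w\rangle|$ are at most $CM^{-1/2}$. Letting $M\to\infty$, we get $\langle\jh-\beta[q_m],w_\e\rangle\to\langle\jh,w\rangle$. Therefore
\[
\langle h_\e,w_\e\rangle\to\langle\jh,w\rangle-\cE(u_*,w),
\]
which is zero by \eqref{eq:ustar}. This proves \eqref{eq:rep1}.

For \eqref{eq:rep2}, the identity $U(k)u_*=u_*+(e^{\ii k}-1)U_1u_*$ gives
\[
Qu_*=Nu_*+\ii kN(U_1u_*-vu_*)+O(k^2).
\]
By \eqref{eq:U1} and \eqref{eq:ustar}, $\langle\nb,U_1u_*-vu_*\rangle=\langle\jh,u_*\rangle=\chi D_0$. So $U_1u_*-vu_*=D_0\nb+u'$ with $u'\in\cH_0$, and the vector in \eqref{eq:rep2} equals $\ii k\e^{-1}Nu'+O(k^2/\e)$. By \eqref{eq:chain}, for any $h\in\mathcal D$ its norm $|\cdot|_*$ is at most
\[
|k|\e^{-1}\hn h+|k|\ell\,\|Nu'-h\|+Ck^2\ell .
\]
The choice $h=0$ gives the uniform bound. Since $k/\e\to0$, $Nu'\to u'$ and $\mathcal D$ is dense in $\cH_0$, we also get \eqref{eq:rep2}.
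\end{proof}

\subsection{Additive functionals}

Let $\cS_0$ be the space of real Schwartz functions $\psi$ whose Fourier transform $\hat\psi(p)=\int\psi(y)e^{-\ii py}dy$ has compact support. Put $\psi_s(x)=\psi((x-vs)/L)$. For large $L$ and $|k|\le\pi$, Poisson summation gives
\[
\sum_x\psi_s(x)e^{-\ii kx}=Le^{-\ii kvs}\hat\psi(Lk).
\]
For a bounded measurable family $h(k)\in\cH$, define the function $h(\psi_s)$ by
\[
[h(\psi_s)]_k=Le^{-\ii kvs}\hat\psi(Lk)\,h(k).
\]
We identify a function $g$ of finite width with the family $[g]_k$. Then $g(\psi_s)=\sum_x\psi_s(x)\tau^xg$. Note that $P(h(\psi_{s+1}))=(Qh)(\psi_s)$.

\begin{lemma}\label{lem:var}
Let $S\ge1/\e$ be an integer. For every $s_0$,
\[
\E\Big|L^{-3/2}\sum_{s=s_0}^{s_0+S-1}h(\psi_s)(\omega_s)\Big|^2\le\frac{CS}{\e L^2}\int|\hat\psi(p)|^2\,|h(p/L)|_*^2\,dp ,
\]
where the norm is taken with $k=p/L$ and $\ell=\sqrt{S/\e}$.
\end{lemma}

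\begin{proof}
Here $\e A=1+S^{-1}-Q$. Let $w=(\e A)^{-1}h$ and $G_s=w(\psi_s)$. The sum over $s$ equals
\[
G_{s_0}(\omega_{s_0})-G_{s_0+S}(\omega_{s_0+S})+\frac1S\sum_sG_s(\omega_s)+\sum_s\big(G_{s+1}(\omega_{s+1})-PG_{s+1}(\omega_s)\big).
\]
The terms of the last sum are martingale increments. For each $k$ we have
\[
\|w\|^2\le\e S\|w\|_1^2,\qquad\|w\|^2-\|Qw\|^2\le2\e\|w\|_1^2,\qquad\|w\|_1=|h|_*/\e .
\]
The claim follows by Plancherel's identity.
\end{proof}

Fix $T>0$ and consider times in $[0,T]$. Constants may depend on $T$, and $o(1)$ denotes a random variable that tends to zero in $L^2$. Put $s(t)=\lfloor\e L^2t\rfloor$ and
\begin{align*}
I_t(h;\psi)&=L^{-3/2}\sum_{0\le s<s(t)}h(\psi_s)(\omega_s),\\
Y^\e_t(\varphi)&=L^{-1/2}\sum_x\varphi_{s(t)}(x)\,\nb_x(\omega_{s(t)}).
\end{align*}
For fixed $t<t'$ and $p$, the parameters in Lemma \ref{lem:var} with $S=s(t')-s(t)$ form an admissible sequence, by \eqref{eq:scale}, for a $\Gamma$ that depends only on $T$ and $\gamma$.

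To relate these quantities to the height function, put
\[
H_s(x)=H(x,s+1-x),\qquad H_s(\psi)=L^{-3/2}\sum_x\psi_s(x)H_s(x).
\]
By \eqref{eq:H},
\[
H_s(x+1)-H_s(x)=\nb_x(\omega_s),\qquad H_s(x)-H_{s-1}(x)=-\bar W_x(\omega_s).
\]
Sum by parts and use $(e^{\ii kv}-1)/(1-e^{-\ii k})=v+O(|k|)$. This gives, in $L^2$,
\[
H_s(\psi)-H_{s-1}(\psi)=-L^{-3/2}\jh(\psi_s)(\omega_s)+O(L^{-2}).
\]
Similarly $Y_t^\e(\varphi)=-H_{s(t)}(\varphi')+o(1)$ for $\varphi\in\cS_0$. Therefore
\begin{equation}\label{eq:cont}
Y^\e_t(\varphi)-Y^\e_0(\varphi)=I_t(\jh;\varphi')+o(1).
\end{equation}
Moreover, uniformly in $s$ and in $0\le S\le T\e L^2$,
\begin{equation}\label{eq:equi}
\E|H_{s+S}(\psi)-H_s(\psi)|^2\le C\|\psi\|_{L^2}^2\frac S{\e L^2}+C_\psi\big(\e^2+(\e L)^{-2}\big).
\end{equation}
For $S\ge1/\e$ this follows from Lemma \ref{lem:var} and \eqref{eq:K1}. For smaller $S$ it follows from the triangle inequality.

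\subsection{Forward and backward martingales}

Fix $\varphi\in\cS_0$ and put $\psi=\varphi'$. For real $w\in\cH$ with $\cE(w)<\infty$, let $F_s=\e^{-1}L^{-3/2}w(\psi_s)$ and
\begin{align*}
M_t^\e(w)&=\sum_{0\le s<s(t)}\big(F_s(\omega_s^\sharp)-NF_s(\omega_s)\big),\\
\check M_t^\e(w)&=\sum_{0\le s<s(t)}\big(F_s(\omega_s)-NF_s(\omega_s^\sharp)\big).
\end{align*}
The terms of the first sum are centered given the past. Since $N$ is reversible and $\Phi$ is invertible, those of the second are centered given the future. Each sum has second moment
\begin{equation}\label{eq:M2}
s(t)\big(\|F_0\|^2-\|NF_0\|^2\big)\le2t\|\psi\|_{L^2}^2\cE(w).
\end{equation}

\begin{lemma}\label{lem:clt}
Each of $M^\e(w)$ and $\check M^\e(w)$ converges in finite-dimensional distributions to a Brownian motion with variance $2\|\psi\|_{L^2}^2\cE(w)$.
\end{lemma}

\begin{proof}
By \eqref{eq:M2} and truncation in the product basis, we may assume that $w$ is local. One increment then has the form $\e^{-1}L^{-3/2}\sum_x\psi_s(x)X_x$. The variables $X_x$ are centered and finitely dependent, and their second and fourth moments are $O(\e)$. Their conditional covariances vanish beyond a fixed distance, and they are local functions of size $O(\e)$ in $L^2$.

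The conditional variance of an increment therefore has mean asymptotic to $2\|\psi\|_{L^2}^2\cE(w)/(\e L^2)$, and standard deviation $O(\e^{-1}L^{-5/2})$. The fourth moment of an increment is $\e^{-4}L^{-6}O(\e L+\e^2L^2)=O((\e L^2)^{-2})$. The martingale central limit theorem applies, in reversed time for $\check M^\e$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Put $\cA_t^\e(\varphi)=\beta I_t(q_m;\varphi')$. Then
\begin{align*}
Y_t^\e(\varphi)-Y^\e_0(\varphi)-\cA^\e_t(\varphi)&=D_0\int_0^tY^\e_{t'}(\varphi'')\,dt'+M^\e_t(u_*)+o(1)\\
&=-D_0\int_0^tY^\e_{t'}(\varphi'')\,dt'+\check M^\e_t(u_*)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
We combine Lemma \ref{lem:var}, Proposition \ref{prop:replace} and dominated convergence in $p$. By \eqref{eq:cont} and \eqref{eq:rep1}, the left side is $I_t(\cK_\e u_*;\psi)+o(1)$. By \eqref{eq:rep2}, with $F_s$ defined from $w=u_*$,
\[
I_t(\cK_\e u_*;\psi)=D_0\int_0^tY^\e_{t'}(\varphi'')\,dt'+\sum_{0\le s<s(t)}(F_s-PF_{s+1})(\omega_s)+o(1).
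\]
Since $\|F_s\|=O(1/(\e L))$, the last sum equals
\[
\sum_{0\le s<s(t)}\big(UF_{s+1}(\omega_s^\sharp)-NUF_{s+1}(\omega_s)\big)+o(1).
\]
As $U(0)u_*=u_*$, we have $\|UF_{s+1}-F_s\|=O(\e^{-1}L^{-2})$. Replacing $UF_{s+1}$ by $F_s$ thus produces a martingale error of variance $O(1/(\e L^2))$. This proves the first equality.

For the second, the definitions give the exact identity
\[
M^\e_t(Nu_*)+\check M^\e_t(u_*)=I_t\big(\cK_\e(1+N)u_*;\psi\big).
\]
Since $\cE(u_*-Nu_*)\to0$, the bounds \eqref{eq:dir} and \eqref{eq:M2} allow us to replace $Nu_*$ by $u_*$ on both sides. Hence $2I_t(\cK_\e u_*;\psi)=M_t^\e(u_*)+\check M_t^\e(u_*)+o(1)$. Subtracting the first equality gives the second.
\end{proof}

\subsection{Convergence to the stochastic Burgers equation}

Let $\iota_\delta=\delta^{-1}\mathbf 1_{[0,\delta)}$ and
\[
\cQ_\delta(Y;\varphi)=\int\varphi'(y)\,Y\big(\iota_\delta(\cdot-y)\big)^2dy .
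\]
We use the following result, with the numbering of the arXiv version.

\begin{theorem*}[Theorem 2.4 and Remarks 2.7, 2.9 in \cite{GP}]
Let $Y_t(\varphi)$ and $\cA_t(\varphi)$ be continuous processes, indexed linearly by Schwartz functions $\varphi$, with the following properties.
\begin{enumerate}
\item Each $Y_t$ is a white noise with variance $\chi$.
\item The process $\cA(\varphi)$ has zero quadratic variation, and
\[
\cA_t(\varphi)=-\lambda_0\lim_{\delta\to0}\int_0^t\cQ_\delta(Y_{t'};\varphi)\,dt'.
\]
\item The process $Y_t(\varphi)-Y_0(\varphi)-\cA_t(\varphi)-D_0\int_0^tY_{t'}(\varphi'')dt'$ is a martingale for the filtration of $(Y,\cA)$, with quadratic variation $2D_0\chi\|\varphi'\|_{L^2}^2t$.
\item For each $T$, the pair $(Y_{T-t},\cA_{T-t}-\cA_T)_{t\le T}$ also has property \textup{(3)}.
\end{enumerate}
Then $Y$ has the law of $\partial_y\mathfrak h_{D_0,\lambda_0,\chi}$.
\end{theorem*}

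\begin{proposition}\label{prop:SBE}
The finite-dimensional distributions of $Y^\e_t(\varphi)$, $t\ge0$, $\varphi\in\cS_0$, converge to those of $\partial_y\mathfrak h_{D_0,-\gamma\beta,\chi}$.
\end{proposition}

\begin{proof}
We first show that for $t_1<t_2$ and $\delta\le1$,
\begin{multline}\label{eq:energy}
\limsup_{\e\to0}\E\Big|\cA^\e_{t_2}(\varphi)-\cA^\e_{t_1}(\varphi)-\gamma\beta\int_{t_1}^{t_2}\cQ_\delta(Y^\e_t;\varphi)\,dt\Big|^2\\
\le C\delta(t_2-t_1)\|\varphi\|_{H^2}^2 .
\end{multline}
Let $m'=\lceil\delta L\rceil$. By \eqref{eq:BG} and Lemma \ref{lem:var}, replacing $q_m$ by $q_{m'}$ in $\cA^\e$ causes an error of the allowed size. Since $L^{-3/2}\e L^2\to\gamma$, it remains to compare $q_{m'}(\psi_s)$ with $\cQ_\delta(Y^\e;\varphi)$ at a fixed time.

Both are quadratic forms in the independent variables $L^{-1/2}\nb_x$. The diagonal part of $\cQ_\delta$ tends in $L^2$ to $\chi\delta^{-1}\int\psi=0$. The off-diagonal kernels converge to
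\[
2\delta^{-2}(\delta+y-y')\,\psi(y)\qquad\text{and}\qquad2\delta^{-2}\int_{y'-\delta}^y\psi ,
\]
on $\{y<y'<y+\delta\}$, and to zero for $y'>y+\delta$. Their squared distance in $L^2(\R^2)$ is at most $C\delta\|\psi'\|_{L^2}^2$. This proves \eqref{eq:energy}.

The variables $Y^\e_t(\varphi)$, $M_t^\e(u_*)$ and $\check M^\e_t(u_*)$ are linear in $\varphi$. Their $L^2$ norms are asymptotically at most $C\|\varphi\|_{H^1}$. By \eqref{eq:equi} and \eqref{eq:M2}, they are asymptotically equicontinuous in $t$ in $L^2$. By a diagonal argument, every subsequence has a further subsequence along which all their joint finite-dimensional distributions converge. The limit $(Y,M,\check M)$ extends by continuity to all Schwartz functions $\varphi$.

Each $Y_t$ is a white noise with variance $\chi$. By Lemma \ref{lem:clt}, $M$ and $\check M$ are Brownian motions with variance $2D_0\chi\|\varphi'\|_{L^2}^2$. By uniform integrability, the increments of $M$ are centered given the past of $Y$, and those of $\check M$ are centered given its future.

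The integrals in Lemma \ref{lem:decomp} and \eqref{eq:energy} converge jointly with these variables. Indeed, we may replace $\iota_\delta$ by an $L^2$-close element of $\cS_0$, and the integrals in $y$ and $t$ by Riemann sums. The errors are small uniformly for small $\e$, by \eqref{eq:equi} and the moment bounds for sums of independent variables.

Define $\cA_t(\varphi)=Y_t(\varphi)-Y_0(\varphi)-D_0\int_0^tY_{t'}(\varphi'')dt'-M_t$. By Lemma \ref{lem:decomp} it is the limit of $\cA_t^\e(\varphi)$, so the bound \eqref{eq:energy} holds for $(Y,\cA)$. This gives the limit in property (2) with $\lambda_0=-\gamma\beta$. In particular, an increment of $\cA$ is a function of $Y$ on the same time interval.

For white noise, $\E|\cQ_\delta(Y_t;\varphi)|^2\le C\|\varphi'\|_{L^2}^2/\delta$. Choosing $\delta=\sqrt{t_2-t_1}$ gives
\[
\E|\cA_{t_2}(\varphi)-\cA_{t_1}(\varphi)|^2\le C(t_2-t_1)^{3/2}\|\varphi\|_{H^2}^2,\qquad t_2-t_1\le1 .
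\]
Hence $\cA(\varphi)$ has a continuous version with zero quadratic variation, and $Y(\varphi)$ has a continuous version. The two equalities of Lemma \ref{lem:decomp} give properties (3) and (4). The theorem of \cite{GP} now identifies the limit.
\end{proof}

\subsection{Convergence of the height function}

Fix $\psi\in\cS_0$ with $\int\psi=1$, and put $\psi^{\delta,y}=\delta^{-1}\psi((\cdot-y)/\delta)$. Let $\varphi^{\delta,y}\in\cS_0$ be the primitive of $\psi^{1/\delta,0}-\psi^{\delta,y}$. Suppose that the integers $s=s_\e$ and $x=x_\e$ satisfy
\begin{equation}\label{eq:point}
\frac s{\e L^2}\to t,\qquad\frac{x-vs}L\to y .
\end{equation}
Consider the four differences
\begin{gather*}
L^{-1/2}H_s(x)-H_s(\psi^{\delta,y}),\qquad H_0(\psi^{\delta,0})-L^{-1/2}H_0(0),\\
H_s(\psi^{\delta,y})-H_{s(t)}(\psi^{\delta,y}),\qquad H_{s(t)}(\psi^{1/\delta,0})-H_0(\psi^{1/\delta,0}).
\end{gather*}
The second moment of each is asymptotically at most $C\delta$. For the first two, this holds because $H_s(\cdot)$ has centered i.i.d.\ increments and the weights $L^{-1}\psi^{\delta,y}_s$ sum exactly to $1$. For the last two it follows from \eqref{eq:equi}. Since $L^{-1/2}H_0(0)=o(1)$, we conclude that
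\begin{equation}\label{eq:HY}
\limsup_{\e\to0}\E\big|L^{-1/2}H_s(x)-Y^\e_t(\varphi^{\delta,y})+Y^\e_0(\varphi^{\delta,0})\big|^2\le C\delta .
\end{equation}

Let $\mathfrak h=\mathfrak h_{D_0,-\gamma\beta,\chi}$ and $Y=\partial_y\mathfrak h$. The field $y\mapsto\mathfrak h(t,y)-\mathfrak h(0,y)$ is a translation-covariant function of $Y_0$ and $\xi$, so it is stationary and ergodic. It is centered and square integrable; see \cite{BQS} for its variance. By the mean ergodic theorem, its integral against $\psi^{1/\delta,0}$ tends to zero. Therefore
\[
Y_t(\varphi^{\delta,y})-Y_0(\varphi^{\delta,0})\to\mathfrak h(t,y)\qquad\text{in }L^2\text{ as }\delta\to0 .
\]
With \eqref{eq:HY} and Proposition \ref{prop:SBE}, this shows that $L^{-1/2}H_s(x)$ converges in law to $\mathfrak h(t,y)$, jointly for finitely many points satisfying \eqref{eq:point}.

It remains to return to the original coordinates. Put $a=1-v$. By \eqref{eq:convert}, the lattice point in \eqref{eq:heps} satisfies \eqref{eq:point} with limit $(t/a,ay)$. So $h^\e(t,y)$ converges to $\mathfrak h(t/a,ay)$. This change of variables multiplies the viscosity and the nonlinearity in \eqref{eq:KPZ} by $a^{-3}$, and the variance by $a$. By \eqref{eq:convert} and \eqref{eq:DD0},
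\[
a^{-3}D_0=D,\qquad-a^{-3}\gamma\beta=-\tfrac12\gamma j''(\rho),\qquad a\chi=\chi_1 .
\]
This proves Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:BBS}}\label{sec:final}

By Theorems \ref{thm:gap} and \ref{thm:main}, it is enough to verify (B) for the rule \eqref{eq:R}. We use the number of domain walls, which is twice the number of solitons.

Call a vertex \emph{idle} if its input is $(0,0)$ or $(1,K)$. In the deterministic dynamics a box is flipped exactly when its vertex is not idle. Consider two consecutive vertices in a row, with incoming boxes $a_1,a_2$, outgoing boxes $a_1',a_2'$, and idle indicators $\pi^{(1)},\pi^{(2)}$. Then
\begin{equation}\label{eq:walls}
\mathbf 1_{\{a_1'\ne a_2'\}}-\mathbf 1_{\{a_1\ne a_2\}}=\pi^{(2)}-\pi^{(1)} .
\end{equation}
This is clear if $\pi^{(1)}=\pi^{(2)}$. If only the first vertex is idle, the carrier leaves it empty with $a_1=0$ or full with $a_1=1$. This forces $a_2\neq a_1$, and then $a_2'=a_1'$. If only the second is idle, the first has just emptied or filled the carrier. This forces $a_1=a_2$, and then $a_1'\ne a_2'$.

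Let $\pi_x$ indicate that cell $x$ is idle, and put $d=\mathbf 1_{\{\eta_{-1}\ne U\eta_0\}}$. In light-cone coordinates, \eqref{eq:walls} reads $Ud-d=U\pi_0-\pi_{-1}$. After centering, the pair
\[
f=d-\pi_0,\qquad J=-\pi_{-1}
\]
is therefore a local conservation law. We have $\E[d]=2\rho(1-\rho)$. Writing $\varpi=\E[\pi_0]$, we get
\[
\frac{d}{d\rho}\E[J]-v\frac d{d\rho}\E[f]=-(1-v)\Big(\frac{d\varpi}{d\rho}+2(1-2\rho)\frac{\chi_2}{\chi_1}\Big).
\]
Put $z=e^{-2\vartheta}$, so that $1-2\rho=\tanh\vartheta$ and $d\rho/d\vartheta=-2\chi_1$. Then (B) holds as soon as
\[
\Xi=4\chi_2\tanh\vartheta-\frac{d\varpi}{d\vartheta}
\]
is nonzero.

For $K=\infty$ we have $\vartheta>0$, $\varpi=\tanh\vartheta$ and $4\chi_2=\sinh^{-2}\vartheta$. Hence $\Xi=(\coth\vartheta-1)/\cosh^2\vartheta>0$.

For finite $K$,
\[
\varpi=\tanh\vartheta\,\coth((K+1)\vartheta),\qquad4\chi_2=\frac1{\sinh^2\vartheta}-\frac{(K+1)^2}{\sinh^2((K+1)\vartheta)} ,
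\]
and so
\[
\Xi=\frac{\sinh(K\vartheta)\sinh((K+1)\vartheta)-\frac12K(K+1)\sinh\vartheta\,\sinh(2\vartheta)}{\sinh\vartheta\,\cosh^2\vartheta\,\sinh^2((K+1)\vartheta)} .
\]
For $\vartheta\ne0$, the function $i\mapsto\sinh(i|\vartheta|)/i$ is strictly increasing. The numerator is therefore positive when $K\ge2$ and $\rho\ne1/2$. This proves (B), and hence Theorem \ref{thm:BBS}.

\appendix

\section{Proof of Lemma \ref{lem:static}}\label{app:static}

(1) Fix the number of balls in $\Lambda$, and join two configurations if they differ on one bond only. This graph is connected. Indeed, a ball can be moved to an adjacent site whenever that site is not full, and every site can hold at least one ball. So all balls can be pushed as far to the left as possible. States of a site with the same ball number are also joined.

Choose a spanning tree of this graph. The measure $\mu$ is uniform on its vertices, so $g$ sums to zero over them. Hence $g$ is a unique linear combination of the functions $\mathbf 1_\sigma-\mathbf 1_{\sigma'}$, where $\{\sigma,\sigma'\}$ is an edge of the tree. The coefficients are bounded by $\sum_\sigma|g(\sigma)|$. Each of these functions is annihilated by $\Pi_e$ for the corresponding bond $e$. Grouping the terms by bonds, for every ball number, defines $g_e$. The number of configurations grows at most polynomially in the number of balls, so $g_e$ is local.

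(2) Let $\nu$ be the number of balls in $\Lambda$. The law of $n$ has span $1$, and $g$ is neutral. Hence
\[
|\E[ge^{\ii\vartheta\nu}]|\le C\vartheta^2e^{-M\vartheta^2/C},\qquad|\vartheta|\le\pi .
\]
By Parseval's identity, $\sum_i|\E[g;\nu=i]|^2\le CM^{-5/2}$. Fix $a>0$. By the local central limit theorem, $\mu(\nu=i)\ge c_aM^{-1/2}$ for $|i-\E[\nu]|\le a\sqrt M$ and large $M$. These values of $\nu$ therefore contribute $O(M^{-2})$ to $\|\Pi_\Lambda g\|^2$.

By exchangeability of the cells, $\Pi_\Lambda g$ is the conditional expectation of an average of at least $M/C$ independent translates of $g$. So $\E|\Pi_\Lambda g|^4\le CM^{-2}$. By the Cauchy--Schwarz and Chebyshev inequalities, the remaining values of $\nu$ contribute at most $C/(aM)$. Let $M\to\infty$ and then $a\to\infty$.

\end{document}
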